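\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cG}{\mathcal G}
\newcommand{\hG}{\widehat{\mathcal G}}
\newcommand{\tG}{\widetilde{\mathcal G}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\hr}{\hat\rho}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\ind}{ind}
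\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Exotic components of contact actions]{Exotic components of surface group actions by contact homeomorphisms, and their Maslov indices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The representation varieties of a surface group in certain Lie groups have components which consist of discrete and faithful representations and which are not separated by topological invariants. We show that both phenomena occur in the infinite-dimensional group of antipodally symmetric contact homeomorphisms of the sphere $S^{2n-1}$, which contains $\Sp(2n,\R)$. The Toledo invariant extends to this group, is continuous in the uniform topology, and satisfies the Milnor--Wood inequality with the same constant. Every maximal action is faithful and discrete, although its elements can have arbitrary local contact dynamics. The maximal linear actions of a fixed topological type lie in at least $2^{2g}$ different components.

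\medskip
\noindent\textsc{R\'esum\'e.} Nous \'etendons l'invariant de Toledo aux actions d'un groupe de surface par hom\'eomorphismes de contact de $S^{2n-1}$ commutant \`a l'antipodie. L'in\'egalit\'e de Milnor--Wood subsiste avec la m\^eme constante. Les actions maximales sont fid\`eles et discr\`etes, et forment au moins $2^{2g}$ composantes connexes.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be the fundamental group of a closed oriented surface. For a few Lie groups $G$, the space $\Hom(\Gamma,G)$ has components with two unexpected properties. Every representation in them is discrete and faithful, and the topological type of the flat bundle does not tell them apart. A basic problem is to find out what causes such exotic components, and how widely they occur.

The first examples beyond Teichm\"uller space were the Hitchin components for split groups \cite{Hit} and the maximal components for Hermitian groups \cite{Got,BIW}. Aparicio-Arroyo, Bradlow, Collier, Garc\'ia-Prada, Gothen and Oliveira found a third family, for $\SO(p,q)$ \cite{note,full}. These are now explained on the Higgs bundle side by the general Cayley correspondence \cite{BCGGO}, and on the side of representations by positivity \cite{GLW,BGLPW}. Both explanations rest on the structure theory of semisimple groups.

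There is one classical indication that the phenomenon goes beyond Lie theory. Wood \cite{Wood} proved that Milnor's inequality \cite{Mil} holds for all actions of $\Gamma$ by orientation-preserving homeomorphisms of the circle. Matsumoto \cite{Mat} proved that the extremal actions are semi-conjugate to Fuchsian ones. Their arguments use the cyclic order of the circle.

The purpose of this paper is to establish the same phenomenon in every rank. We replace $\Sp(2n,\R)$ by the group of all uniform limits of contactomorphisms of $S^{2n-1}$ which are isotopic to the identity through contactomorphisms commuting with the antipodal map. For this group we prove the sharp Milnor--Wood inequality, we show that maximal actions are faithful and discrete, and we construct an invariant which separates exotic components. In particular, a maximal representation in $\Sp(2n,\R)$ remains faithful and discrete under arbitrarily large non-linear deformations, even non-differentiable ones.

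Our main tool is Givental's non-linear Maslov index \cite{Giv}, as developed by Granja, Karshon, Pabiniak and Sandon \cite{GKPS} and by Allais, Arlove and Sandon \cite{AAS}. It is known to be a quasimorphism, and this already gives a non-sharp bound for smooth actions. We extend the index, together with its parity, to contact homeomorphisms. For earlier $C^0$-continuity results on spectral invariants in other settings, see \cite{She,SS}.

The comparison of a quasimorphism with the Fuchsian rotation number comes from the work of Burger, Iozzi and Wienhard \cite{BIW} and of Calegari \cite{Cal}, whose immersion theorem we use. Ben Simon, Burger, Hartnick, Iozzi and Wienhard \cite{BBHIW} deduced faithfulness and discreteness from such a comparison for Hermitian Lie groups. Here we obtain an exact formula for the integer index itself, and not only for its homogenization. This exactness yields both the quantitative discreteness and the exotic invariant.

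Two limitations should be stated at the outset. We extend the Hermitian mechanism only, and we prove no non-linear version of the $\SO(p,q)$ components with $p>2$. Also, we give a lower bound for the number of maximal components, not a complete count.

\section{The main result}

Fix a closed oriented surface $S$ of genus $g\geq2$, with fundamental group
\[
\Gamma=\langle a_1,b_1,\dots,a_g,b_g\mid [a_1,b_1]\cdots[a_g,b_g]\rangle .
\]
Let $n\geq 2$. Give the unit sphere $S^{2n-1}\subset\C^n$ its angular distance and the contact form $\sum(x_idy_i-y_idx_i)$. The Reeb flow is $r_t(p)=e^{it}p$.

\begin{definition}
Let $\cG^\infty$ be the identity component of the group of smooth contactomorphisms of $S^{2n-1}$ which commute with the antipodal map. The group $\cG$ of contact homeomorphisms is the closure of $\cG^\infty$ in $\mathrm{Homeo}(S^{2n-1})$. Its topology is defined by the right-invariant metric $d(f,f')=\max_p\dist(f(p),f'(p))$.
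\end{definition}

The group $\Sp(2n,\R)$ embeds in $\cG^\infty$ through its action on rays. We refer to homomorphisms $\Gamma\to\cG$ as \emph{actions}, and to those with values in $\Sp(2n,\R)$ as \emph{linear} actions. The space $\Hom(\Gamma,\cG)$ has the topology induced from $\cG^{2g}$.

\begin{proposition}\label{cover}
There is a central extension of topological groups $\Z\to\hG\to\cG$, which is a covering map, and which restricts to the universal cover of $\Sp(2n,\R)$.
\end{proposition}

The group $\hG$ is constructed in Section~\ref{sec:C0}. Given an action $\rho$, choose lifts $A_i,B_i\in\hG$ of $\rho(a_i),\rho(b_i)$ and put
\[
\tau(\rho)=[A_1,B_1]\cdots[A_g,B_g]\in\Z .
\]
This \emph{Toledo invariant} is independent of the lifts and locally constant on $\Hom(\Gamma,\cG)$. For linear actions it is the usual one. We call $\rho$ \emph{maximal} if $|\tau(\rho)|=n(g-1)$. The maximal actions therefore form a union of connected components.

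\begin{theorem}[Main Theorem]\label{main}\leavevmode
\begin{enumerate}
\item Every action $\rho:\Gamma\to\cG$ satisfies $|\tau(\rho)|\leq n(g-1)$.
\item Every maximal action $\rho$ is faithful and has discrete image. More precisely, there are $t,C>0$ such that for all $0<s\leq1$ the set
\[
E(s,t)=\{\gamma\in\Gamma:\ \dist(\rho(\gamma)p,\rho(\gamma)q)\leq t\ \text{ whenever }\dist(p,q)\leq s\}
\]
has at most $C/s$ elements.
\item For each sign there is a locally constant map
\[
w:\{\rho\in\Hom(\Gamma,\cG):\ \tau(\rho)=\pm n(g-1)\}\longrightarrow H^1(S,\Z_2)
\]
which is already surjective on the linear actions.
\end{enumerate}
\end{theorem}

Linear actions with the same Toledo invariant have isomorphic underlying bundles. The components separated by $w$ are thus exotic in the sense of \cite{note}.

\begin{corollary}
The linear actions with $\tau=n(g-1)$ all have the same topological type, but they meet at least $2^{2g}$ connected components of $\Hom(\Gamma,\cG)$. Each of these components consists entirely of faithful actions with discrete image.
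\end{corollary}

\begin{remark}
The estimate in (2) implies the first assertion of (2). Indeed, given $f\in\cG$, all $\gamma$ with $d(\rho(\gamma),f)\leq t/3$ lie in one set $E(s,t)$, so there are finitely many of them. The estimate also shows that only $O(R)$ of the maps $\rho(\gamma)$ are $R$-Lipschitz.
\end{remark}

\section{Special cases}

We now place the theorem among the known results, and show that the maximal components contain much more than the linear actions. Throughout the paper, $j:\Gamma\to\SL(2,\R)$ denotes a lift of a Fuchsian representation. It has $\tau(j)=\pm(g-1)$, and both signs occur.

\subsection{The circle}
In the excluded case $n=1$, the group $\cG$ is the double cover of $\mathrm{Homeo}_+(\R\mathrm P^1)$. Part (1) is then Wood's inequality, faithfulness and discreteness follow from Matsumoto's theorem, and $w$ records the choice of a spin structure.

\subsection{Linear actions}\label{sec:linear}
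Direct sums of $n$ representations in $\SL(2,\R)$ realize every integer $\tau$ with $|\tau|\leq n(g-1)$. So (1) is sharp. For the sum $j^{\oplus n}$, the Lipschitz constant of $\gamma$ is $\|j(\gamma)\|^2$. This is the exponential of the distance by which $j(\gamma)$ moves the base point of the hyperbolic plane. So the order of growth in (2) is also sharp.

For linear actions, faithfulness and discreteness are due to \cite{BIW}. Their maximal components carry the Stiefel--Whitney classes of the Cayley partner as invariants \cite{Got,GGM,GW}. We will see that, up to an additive constant, $w$ takes the value $\epsilon$ on
\begin{equation}\label{models}
\rho_\epsilon=\big((-1)^\epsilon j\big)\oplus j^{\oplus(n-1)},\qquad \epsilon\in\Hom(\Gamma,\Z_2).
\end{equation}
It should therefore be regarded as a non-linear first Stiefel--Whitney class. For $n=2$ the linear invariant is the one which labels maximal components for $\SO_0(2,3)$ in \cite[\S3.3]{note}.

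\subsection{Non-linear actions}\label{sec:nonlinear}
Choose $j$ so that $j(b_1)$ has positive trace. Let $\rho_0$ be the composition of $j$ with the irreducible representation $\SL(2,\R)\to\Sp(2n,\R)$. This is a Hitchin representation, and it is maximal.

\begin{proposition}\label{bend}
There is an open ball $D\subset S^{2n-1}$ with the following property. If $f$ is the time-one map of any compactly supported contact isotopy of $D$, then the path component of $\rho_0$ in $\Hom(\Gamma,\cG)$ contains an action $\rho_f$ with $\rho_f(b_1)|_D=f$.
\end{proposition}

\begin{proof}
Write $A=\rho_0(a_1)$ and $B=\rho_0(b_1)=\exp X$, and let $p$ be a unit eigenvector for the top eigenvalue of $X$. Let $\xi_1,\dots,\xi_{2n}$ be coordinates in an eigenbasis of $A$, ordered by decreasing modulus of the eigenvalue. Since $j(a_1)$ and $j(b_1)$ have no common fixed point, $\xi_1(p)\xi_{2n}(p)\neq0$. The map $A$ adds a non-zero constant to $\log|\xi_1/\xi_{2n}|$. So if $D'$ is a small ball about $p$, the sets $\pm A^kD'$, $k\in\Z$, are pairwise disjoint, and their diameters tend to zero as $k\to\pm\infty$.

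The flow of $-X$ fixes $p$. Cutting off its contact Hamiltonian gives a contact isotopy supported in $D'$ whose time-one map $u_0$ equals $B^{-1}$ on a smaller ball $D\ni p$. Put $u=u_0f$, extended symmetrically to $-D'$ and by the identity elsewhere. The partial products of
\[
U=\prod_{k\in\Z}A^kuA^{-k}
\]
converge uniformly, as do their inverses. Hence $U\in\cG$. Since $U$ commutes with $A$, we have $[A,BU]=[A,B]$. Define $\rho_f(b_1)=BU$, leaving the other generators unchanged. On $D$ we have $BU=Bu_0f=f$. Applying the construction to an isotopy from the identity to $u$ joins $\rho_0$ to $\rho_f$.
\end{proof}

If $f\neq\mathrm{id}$, then $\rho_f(b_1)$ is non-trivial and fixes an open set pointwise. So $\rho_f$ is not topologically conjugate to a linear action.

\section{What is actually proved: the index formula}

We construct two functions $\nu^-\leq\nu^+$ from $\hG$ to $\Z$, the lower and upper Maslov indices. An element on which they agree is called \emph{regular}, and the common value is denoted by $\nu$. The regular elements form an open set on which $\nu$ is locally constant. The Reeb flow lifts to a one-parameter subgroup of $\hG$, still written $r_t$.

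Let $\Lambda$ be the preimage of $j(\Gamma)$ in the universal cover of $\SL(2,\R)$. It acts on the line $\R$ of angles of rays, commuting with translation by $\pi$. The kernel of $\Lambda\to\Gamma$ is generated by translation by $2\pi$, which we also write $r_{2\pi}$. Let $\rot:\Lambda\to\Z$ be the translation number divided by $\pi$. It is a homogeneous quasimorphism.

Suppose that $\rho$ is maximal, and choose $j$ with $\tau(\rho)=n\tau(j)$. The loop $r_{2\pi}$ is $n$ times the generator of $\pi_1\Sp(2n,\R)$. Hence any choice of lifts of the generators defines a lift $\hr:\Lambda\to\hG$ of $\rho$ with $\hr(r_{2\pi})=r_{2\pi}$. Parts (2) and (3) of the Main Theorem are consequences of the following.

\begin{theorem}\label{index}
Let $\rho$ be maximal. There is a homomorphism $\psi:\Gamma\to\Z$ such that, whenever $\lambda\in\Lambda$ lies over $\gamma\neq1$, the element $\hr(\lambda)$ is regular and
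\[
\nu(\hr(\lambda))=n\rot(\lambda)+\psi(\gamma).
\]
\end{theorem}

\subsection{The smooth index}
Let $\tG^\infty$ be the universal cover of $\cG^\infty$ for the smooth topology. It is also the universal cover of the identity component of the contactomorphism group of $\R\mathrm P^{2n-1}$. Let $Z$ be the kernel of the projection $\tG^\infty\to\cG^\infty$, $x\mapsto\bar x$. We use the following part of \cite[Theorem 1.1]{AAS}. Floors and ceilings in it are taken in $\pi\Z$.

\begin{theorem}[Allais--Arlove--Sandon]\label{AAS}
There is a non-decreasing sequence of functions $c_k:\tG^\infty\to\R$, $k\in\Z$, with the following properties.
\begin{enumerate}
\item[(a)] For each $k$ and $x$ there is $p\in S^{2n-1}$ with $\bar x(p)=e^{ic_k(x)}p$.
\item[(b)] $c_0(1)=0$, \ $c_k(r_tx)=c_k(x)+t$, \ and $c_{k+2n}=c_k+2\pi$.
\item[(c)] $c_{k+l}(xy)\leq c_k(x)+\lceil c_l(y)\rceil$.
\item[(d)] $\lceil c_k\rceil$ is invariant under conjugation, and $\lceil c_k(x)\rceil=-\lfloor c_{1-2n-k}(x^{-1})\rfloor$.
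\end{enumerate}
\end{theorem}

These functions are built from the non-linear Maslov index $\mu$ of \cite{Giv,GKPS}, in such a way that $\mu(x)=-\max\{k:c_k(x)\leq0\}$. Define
\begin{equation}\label{defnu}
\nu^-(x)=-n-\max\{k:c_k(x)\leq0\},\qquad
\nu^+(x)=-n-\max\{k:c_k(x)<0\}.
\end{equation}
Thus $0\leq\nu^+-\nu^-\leq2n$, and $x$ is regular exactly when no $c_k(x)$ vanishes. By (a) and (b), $\nu^\pm(1)=\pm n$. By (d),
\begin{equation}\label{dual}
\nu^\pm(yxy^{-1})=\nu^\pm(x),\qquad \nu^+(x^{-1})=-\nu^-(x).
\end{equation}
By (c), $\nu^-(xy)\leq\nu^-(x)+\nu^-(y)+n$. Taking inverses gives the upper sign in
\begin{equation}\label{tri}
\nu^\pm(xy)\geq\nu^\pm(x)+\nu^+(y)-n .
\end{equation}
The lower sign follows by applying the upper one to $x^{-1}=y\,(xy)^{-1}$.

\begin{lemma}\label{weyl}
If $\nu^+(y)\geq n$, then $c_k(yx)\geq c_k(x)$ for all $k$ and $x$. For arbitrary $y$,
\[
c_{1-2n}(y)\leq c_k(yx)-c_k(x)\leq c_0(y).
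\]
\end{lemma}

\begin{proof}
We have $c_k(x)\geq s$ if and only if $\nu^+(r_{-s}x)>-n-k$. If $\nu^+(y)\geq n$, then \eqref{dual} and \eqref{tri} give
\[
\nu^+(r_{-s}yx)=\nu^+(yxr_{-s})\geq\nu^+(xr_{-s})=\nu^+(r_{-s}x).
\]
This proves the first claim. For the second, apply the first to $r_{-c_{1-2n}(y)}y$ and to $(r_{-c_0(y)}y)^{-1}$. Both have $\nu^+\geq n$.
\end{proof}

Let $z\in Z$. By (a) and (b), the sequence $c_k(z)$ takes values in $2\pi\Z$ and takes each of them $2n$ times. Hence $\nu^\pm(z)=\mu(z)\pm n$ and $\mu(z^{-1})=-\mu(z)$. Applying \eqref{tri} with $y=z$ and $y=z^{-1}$ gives
\begin{equation}\label{centre}
\nu^\pm(zx)=\nu^\pm(x)+\mu(z),\qquad\text{and hence}\qquad c_k(zx)=c_{k+\mu(z)}(x).
\end{equation}
In particular $\mu|_Z$ is a homomorphism. Since $\mu(r_{2\pi})=2n$, it takes the value $2$ on the generator of $\pi_1\Sp(2n,\R)$.

\subsection{Parity}
The next lemma is what allows a $\Z_2$-valued invariant to survive in the uniform topology.

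\begin{lemma}\label{parity}
If $x\in\tG^\infty$ and $d(\bar x,1)<\pi/2$, then $\mu(r_\pi x)$ is even.
\end{lemma}

We first recall the definition of $\mu$ from \cite{GKPS} and \cite[\S2]{AAS}. A path from the identity in $\cG^\infty$ lifts to a path $\Phi_t$ of homogeneous symplectomorphisms of $\C^n\smallsetminus0$. This has a family of generating functions $F_t(\zeta,\eta)$ on $\C^n\times\R^{2N}$. They are even, homogeneous of degree two, and $C^1$ with Lipschitz differential. The fibre-critical set $\Sigma_t=\{\partial_\eta F_t=0\}$ is parametrized by $v\in\C^n$, with
\[
\zeta=\tfrac12(v+V),\qquad \partial_\zeta F_t=i(v-V),\qquad V=\Phi_t(v).
\]
Near $\Sigma_t\smallsetminus0$ the functions are smooth and $\Sigma_t$ is cut out transversally. After stabilization, $F_0$ is a non-degenerate quadratic form $Q(\eta)$, up to a fibre-preserving homogeneous homeomorphism which is a diffeomorphism near $\Sigma_0\smallsetminus 0$.

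For a function $F$ of this kind, let $X(F)$ be the subset $\{F\leq0\}$ of the unit sphere. Let $\ind F$ be the rank of the restriction map in mod $2$ cohomology from the ambient projective space to $X(F)/\pm1$. The index of the path is
\[
\mu=\ind F_0-\ind F_1 .
\]
If $Q$ has $q$ negative squares, then $\ind F_0=2n+q$.

\begin{proof}[Proof of Lemma~\ref{parity}]
Take a path representing $r_\pi x$. The hypothesis says that at $t=1$
\begin{equation}\label{obtuse}
\langle v,V\rangle<0,\quad\text{that is}\quad |v-V|>|v+V|,\qquad\text{for all }v\neq0 .
\end{equation}
In particular the origin is the only critical point of $F_1$.

Suppose that a function $F$, homogeneous of degree two and with Lipschitz differential, has no critical point but the origin. Then the unit ball is an isolating block for the flow of $-\nabla F$, with exit set $X(F)$. The mod $2$ homology Conley index of the origin is therefore $h_*(F)=\widetilde H_{*-1}(X(F);\Z_2)$. We use its standard properties \cite{Con}. It is constant in continuous families of such functions, it satisfies the K\"unneth formula for direct sums, and its Euler characteristic is the degree of $\nabla F$.

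We first show that $h_*(F_1)$ is one-dimensional. Consider
\[
G_{s,t}=F_t(\zeta,\eta)-F_t(\zeta',\eta')+2s\langle i\zeta,\zeta'\rangle .
\]
Its critical points correspond to the pairs $(v,v')$ for which, with $V=\Phi_t(v)$ and $V'=\Phi_t(v')$,
\[
v-V=s(v'+V'),\qquad v'-V'=s(v+V).
\]
If $t=1$ and $0\leq s\leq1$, adding the squared norms of these equations and using \eqref{obtuse} gives $v=v'=0$. If $s=1$ and $t$ is arbitrary, the equations give $v=v'$ and $V=-V'$. Since $v=v'$ also implies $V=V'$, again $v=v'=0$. Hence
\[
h_*(F_1)\otimes h_*(-F_1)=h_*(G_{0,1})\cong h_*(G_{1,1})\cong h_*(G_{1,0}).
\]
Up to a homogeneous homeomorphism, $G_{1,0}$ is the non-degenerate quadratic form $Q(\eta)-Q(\eta')+2\langle i\zeta,\zeta'\rangle$. So the right-hand side is one-dimensional, and so is $h_*(F_1)$.

Thus $X(F_1)$ has the mod $2$ homology of a sphere $S^{a-1}$ for some $a\geq0$. The Gysin sequence of the antipodal double cover gives $\ind F_1=a$. Therefore
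\[
(-1)^{\ind F_1}=\deg\nabla F_1 .
\]
To compute this degree, orient $\Sigma_t\smallsetminus0$ as the regular zero set of $\partial_\eta F_t$. This orientation differs from the one given by $v$ by a sign which does not depend on $t$. At $t=0$ the sign is that of $\det\partial^2_\eta F_0$, namely $(-1)^q$. Counting the preimages of a regular value of the form $(\xi,0)$, we find
\[
\deg\nabla F_1=(-1)^q\deg\big(v\mapsto i(v-V)\big)=(-1)^q ,
\]
because $\langle v-V,v\rangle>0$ for $v\neq 0$. So $\ind F_1\equiv q\equiv\ind F_0\pmod 2$.
\end{proof}

\subsection{The index of a contact homeomorphism}\label{sec:C0}
Suppose that $\delta=d(\bar x,1)<\pi/2$. By (a), every $c_k(x)$ is within $\delta$ of $2\pi\Z$. By (b), the indices $k$ with $|c_k(x)|\leq\delta$ form a block of $2n$ consecutive integers. If $k_0$ is the largest, then $\mu(r_\pi x)=2n-k_0$. So $k_0$ is even by Lemma~\ref{parity}. Taking $x\in Z$ shows that $\mu(Z)=2\Z$.

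Put $\hG^\infty=\tG^\infty/\ker(\mu|_Z)$. This is a central extension of $\cG^\infty$ by $\Z$, the kernel being identified with $\Z$ by $\mu/2$. It restricts to the universal cover of $\Sp(2n,\R)$. By \eqref{centre}, the sequence $c(x)=(c_k(x))_{k\in\Z}$ is defined on $\hG^\infty$, and the kernel acts on it by the even shifts of the index. A non-trivial even shift moves the sequence by at least $2\pi/n$ in the supremum norm, by periodicity.

Since $k_0$ is even, every $f\in\cG^\infty$ with $d(f,1)<\pi/2$ has a unique lift $\hat f\in\hG^\infty$ for which $k_0=0$. Call it the \emph{canonical lift}. Lemma~\ref{weyl} gives
\begin{equation}\label{lip}
\|c(\hat fx)-c(x)\|_\infty\leq d(f,1)\qquad\text{for all }x\in\hG^\infty .
\end{equation}
Set $\delta_0=\pi/(2n+1)$.

\begin{lemma}\label{conj}
Let $y\in\hG^\infty$, $f\in\cG^\infty$ and $f'=\bar yf\bar y^{-1}$. If $d(f,1)$ and $d(f',1)$ are at most $\delta_0$, then $y\hat fy^{-1}$ is the canonical lift of $f'$.
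\end{lemma}

\begin{proof}
Write $y\hat fy^{-1}=z\hat f'$ with $z$ central, and let $N=2n+1$. By \eqref{lip}, $\|c(\hat f^N)-c(1)\|_\infty\leq\pi$. Hence $|\nu^+(\hat f^N)|\leq n$, and the same holds for $\hat f'$. By \eqref{dual} and \eqref{centre}, $N|\mu(z)|\leq2n$. So $z=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
The map $x\mapsto(\bar x,c(x))$ embeds $\hG^\infty$ in the product of $\cG$ with the space of non-decreasing sequences satisfying $c_{k+2n}=c_k+2\pi$. Give the second factor the supremum metric, and let $\hG$ be the closure of the image.

By \eqref{lip}, a sequence in $\cG^\infty$ which converges in $\cG$ lifts to a convergent sequence in $\hG$. Any two convergent lifts eventually differ by a fixed even shift. So the fibres of $\hG\to\cG$ are the orbits of the even shifts. Passing to the limit in \eqref{lip}, and using $2\delta_0<2\pi/n$, we obtain:
\begin{equation}\label{sheet}
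\begin{gathered}
\text{if $x\in\hG$, $f\in\cG$ and $d(f,\bar x)<\delta_0$, then $f$ has a unique lift $y$}\\
\text{with $\|c(y)-c(x)\|_\infty\leq d(f,\bar x)$, and $y$ depends continuously on $f$.}
\end{gathered}
\end{equation}
Thus $\hG\to\cG$ is a covering with deck group $\Z$.

It remains to extend the group law. Let $x_i$ and $y_i$ be sequences in $\hG^\infty$ which converge in $\hG$. For large $i$ and $l$, the elements $x_ix_l^{-1}$ and $y_iy_l^{-1}$ are canonical lifts of maps which tend uniformly to the identity. The maps $\bar x_l^{\pm1}$ are equicontinuous. By Lemma~\ref{conj}, the same statement then holds for $x_l(y_iy_l^{-1})x_l^{-1}$ and for $x_i^{-1}x_l=x_l^{-1}(x_lx_i^{-1})x_l$. Now
\[
x_iy_i=(x_ix_l^{-1})\cdot x_l(y_iy_l^{-1})x_l^{-1}\cdot x_ly_l,
\qquad x_i^{-1}=(x_i^{-1}x_l)\,x_l^{-1}.
\]
By \eqref{lip}, the sequences $x_iy_i$ and $x_i^{-1}$ converge in $\hG$. This holds for all convergent sequences, so multiplication and inversion extend continuously.
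\end{proof}

The functions $c_k$ are continuous on $\hG$ and satisfy (b). Define $\nu^\pm$ on $\hG$ by \eqref{defnu}. Then the regular set is open and $\nu$ is locally constant on it. Moreover,
\[
\nu^-(x)=\liminf_{y\to x}\nu^-(y),\qquad \nu^+(x)=\limsup_{y\to x}\nu^+(y),\qquad y\in\hG^\infty .
\]
In each case one inequality is semicontinuity. For the other, multiply an approximating sequence by $r_{\mp\delta_i}$, with $\delta_i>0$ tending to zero slowly enough. It follows that \eqref{dual}, \eqref{centre} and the upper sign in \eqref{tri} hold on $\hG$. The lower sign in \eqref{tri} and Lemma~\ref{weyl} follow from them as before. In particular, $\nu^+$ and $\nu^-$ are quasimorphisms on $\hG$.

\subsection{The Milnor--Wood inequality and the index formula}
For $A,B\in\hG$, \eqref{dual} and \eqref{tri} give
\begin{equation}\label{comm}
\nu^+([A,B])\geq\nu^-([A,B])\geq\nu^-(A)+\nu^+(BA^{-1}B^{-1})-n=-n .
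\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
The central element $z=\prod[A_i,B_i]$ has $\nu^-(z)=2\tau(\rho)-n$. By \eqref{tri} and \eqref{comm}, $\nu^-(z)\geq-n-2n(g-1)$. So $\tau(\rho)\geq-n(g-1)$. The element $z^{-1}$ is also a product of $g$ commutators, and this gives the opposite bound.
\end{proof}

By an \emph{immersed surface} we mean a compact connected oriented hyperbolic surface $\Sigma$ with non-empty geodesic boundary, together with an orientation-preserving local isometry to $\mathbb H^2/j(\Gamma)$. Since $\pi_1\Sigma$ is free, the induced homomorphism to $\Gamma$ lifts to $\Lambda$. Let $\lambda_1,\dots,\lambda_l\in\Lambda$ be the images of the oriented boundary loops. The sum of their rotation numbers is the relative Euler number of $\Sigma$ (see \cite{Gol,BIW}). So, for one of the two orientations of $\mathbb H^2/j(\Gamma)$, which we now fix, every immersed surface satisfies
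\begin{equation}\label{GB}
\rot(\lambda_1)+\dots+\rot(\lambda_l)=-\chi(\Sigma).
\end{equation}

We use the closed case of Calegari's immersion theorem \cite{Cal}: \emph{if a finite sum of oriented closed geodesics on a closed oriented hyperbolic surface is null-homologous, then there is a finite union of immersed surfaces whose boundary represents a positive multiple of it.} Here a loop which covers a geodesic with degree $k$ counts as $k$ times that geodesic.

\begin{proof}[Proof of Theorem~\ref{index}]
For $\lambda\in\Lambda$ over $\gamma\in\Gamma$, put
\[
\psi^\pm(\gamma)=\nu^\pm(\hr(\lambda))-n\rot(\lambda).
\]
Replacing $\lambda$ by $r_{2\pi}\lambda$ adds $2n$ to both terms, so this depends only on $\gamma$. The functions $\psi^-\leq\psi^+$ are conjugation-invariant quasimorphisms, and $\psi^-(\gamma)=-\psi^+(\gamma^{-1})$. Let $\psi(\gamma)=\lim_{k\to\infty}\psi^+(\gamma^k)/k$ be the homogenization. There is a constant $K$ with $|\psi^+-\psi|\leq K$.

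Let $\Sigma$ be an immersed surface of genus $h$, with boundary loops $\gamma_1,\dots,\gamma_l$. The relation in $\pi_1\Sigma$ expresses $1\in\hG$ as a product of $h$ commutators and the $l$ elements $\hr(\lambda_i)$. By \eqref{tri} and \eqref{comm},
\[
n=\nu^+(1)\geq-nh+\sum_i\nu^+(\hr(\lambda_i))-n(h+l-1).
\]
Since $-\chi(\Sigma)=2h+l-2$, equation \eqref{GB} turns this into
\begin{equation}\label{key}
\psi^+(\gamma_1)+\dots+\psi^+(\gamma_l)\leq2n .
\end{equation}
The bound is independent of $\Sigma$. We apply it to two kinds of covers.

First, by residual finiteness, for every $L$ there is a connected finite cover of $\Sigma$ in which each boundary component has degree at least $L$. If this cover has degree $N\geq L$, it has at most $lN/L$ boundary components. Then \eqref{key} gives $N\sum\psi(\gamma_i)\leq2n+KlN/L$. Dividing by $N$ and letting $L\to\infty$, we get $\sum\psi(\gamma_i)\leq0$ for every immersed surface. By the immersion theorem,
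\[
\psi(\gamma)+\psi(\gamma')-\psi(\gamma\gamma')\leq0\qquad\text{for all }\gamma,\gamma'\in\Gamma .
\]
Replacing $(\gamma,\gamma')$ by $(\gamma'^{-1},\gamma^{-1})$ gives the reverse inequality. So $\psi$ is a homomorphism to $\R$. In particular it sums to zero over the boundary of any immersed surface.

Second, let $\gamma\neq1$. Then $\gamma$ is an oriented boundary loop of an immersed pair of pants. To obtain one, choose a hyperbolic element $\gamma'$ whose two fixed points are very close together and lie on the appropriate side of the axis of $\gamma$. Then take the convex core of the Schottky group generated by $\gamma$ and a high power of $\gamma'$.

For each $N$, this pair of pants has a cyclic cover of degree $N$ whose boundary consists of $N$ copies of $\gamma$ and two other loops. Apply \eqref{key} to this cover and subtract the vanishing sum for $\psi$. We obtain
\[
N\big(\psi^+(\gamma)-\psi(\gamma)\big)\leq2n+2K .
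\]
So $\psi^+(\gamma)\leq\psi(\gamma)$. The same inequality for $\gamma^{-1}$ reads $\psi^-(\gamma)\geq\psi(\gamma)$. Since $\psi^-\leq\psi^+$, the three numbers are equal. Thus $\hr(\lambda)$ is regular, $\psi$ is integer-valued, and the formula holds.
\end{proof}

\subsection{Discreteness}
We prove Theorem~\ref{main}(2). It is enough to treat a subgroup of finite index. Indeed, left multiplication by any of finitely many coset representatives sends $E(s,t')$ into $E(s,t)$ for all $s$, provided $t'$ is small enough in terms of $t$.

We therefore pass to the kernel of $\psi$ modulo $2$, keeping the notation $\Gamma$ and $\Lambda$. Multiplying $\hr$ by the central character $-\psi/2$, we may then assume that $\psi=0$. By Theorem~\ref{index}, and by \eqref{centre} when $\lambda$ is central,
\begin{equation}\label{order}
\nu^+(\hr(\lambda))\geq n\qquad\text{whenever }\lambda(u)\geq u+\pi\text{ for some }u\in\R .
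\end{equation}

Fix an interval $[u,u']\subset\R$ with $0<u'-u<\pi$. Let $I$ be its image in $\R/\pi\Z=\partial\mathbb H^2$.

\begin{lemma}\label{gap}
There is $t>0$ with the following property. Let $\gamma\in E(s,t)$, let $\lambda\in\Lambda$ lie over $\gamma$, and put $[v,v']=\lambda^{-1}[u,u']$. If $\delta\in\Lambda$ satisfies $\delta(v)\geq v'+\pi$, then
\[
c_0(\hr(\delta)x)\geq c_0(x)+s\qquad\text{for all }x\in\hG .
\]
\end{lemma}

\begin{proof}
We first find $\beta\in\Lambda$ with $\rot(\beta)=1$ and $\beta(u)\leq u'$. The group $j(\Gamma)$ contains an element of negative trace, for example the commutator of two simple loops which meet once. After conjugating it, and inverting it if necessary, its repelling and attracting fixed points lift to $u_1$ and $u_2$ with $u<u_1<u_2<u'$. A high odd power of it has a lift $\beta$ with $\rot(\beta)=1$, and $\beta(u)$ is close to $u_2$.

The element $\hr(\beta)$ is regular, with $\nu=n$. Choose $0<t<\delta_0$ such that $|c_k(\hr(\beta))|>t$ for all $k$.

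Now let $\gamma,\lambda,\delta$ be as in the statement, and put $\delta'=\lambda\delta\lambda^{-1}$. Then $\delta'(u)\geq u'+\pi\geq\beta(u+\pi)$. By \eqref{order}, $\nu^+(\hr(\beta^{-1}\delta'))\geq n$.

Consider the path $\sigma_a=\hr(\lambda)r_{-a}\hr(\lambda)^{-1}$, $0\leq a\leq s$. Since $\gamma\in E(s,t)$, we have $d(\bar\sigma_a,1)\leq t$ throughout. By \eqref{sheet} and uniqueness of path lifting,
\[
\|c(\sigma_s\hr(\beta))-c(\hr(\beta))\|_\infty\leq t .
\]
Hence $\nu^+(\sigma_s\hr(\beta))=n$, and \eqref{tri} gives $\nu^+(\sigma_s\hr(\delta'))\geq n$. Conjugating back, $\nu^+(r_{-s}\hr(\delta))\geq n$. Lemma~\ref{weyl} now gives the result.
\end{proof}

\begin{lemma}\label{pack}
If $\gamma_1,\dots,\gamma_M\in E(s,t)$ and the arcs $\gamma_i^{-1}I$ are pairwise disjoint, then $M\leq2+4\pi/s$.
\end{lemma}

\begin{proof}
At most two of the arcs contain $0$ or $\pi/2$. It suffices to show that at most $2\pi/s$ of them lie in $(0,\pi/2)$, since the same argument applies to $(\pi/2,\pi)$. List these arcs from left to right as $[v_i,v_i']$, $1\leq i\leq m$.

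The pairs of fixed points of elements of $j(\Gamma)$ are dense in $\partial\mathbb H^2\times\partial\mathbb H^2$, and the square of any element has a lift with $\rot=0$. So we can choose non-trivial $\lambda_0,\dots,\lambda_m\in\Lambda$ with $\rot=0$, having attracting fixed points $p_i$ and repelling fixed points $q_i$ such that
\[
-\tfrac\pi2<q_m<\dots<q_0<0<p_0<v_1<v_1'<p_1<\dots<v_m'<p_m<\tfrac\pi2 .
\]
Replace all the $\lambda_i$ by high powers. Then $\lambda_{i-1}^{-1}$ sends $v_i$ close to $q_{i-1}+\pi$, which lies in $(q_i+\pi,p_i+\pi)$. So $\lambda_i\lambda_{i-1}^{-1}$ sends $v_i$ close to $p_i+\pi$, and in particular beyond $v_i'+\pi$. This condition is unchanged when the interval is translated by a multiple of $\pi$. Lemma~\ref{gap} therefore gives
\[
c_0(\hr(\lambda_i))\geq c_0(\hr(\lambda_{i-1}))+s,\qquad1\leq i\leq m .
\]
On the other hand, $\hr(\lambda_i)$ is regular with $\nu=0$. This means that $c_{-n}<0<c_{1-n}$ at this element, and so $0<c_0\leq c_n<2\pi$. Hence $ms\leq2\pi$.
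\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Choose a disc $D\subset\mathbb H^2$ whose $\Gamma$-translates are disjoint, and three disjoint closed arcs $I_1,I_2,I_3$, such that every ideal triangle with one vertex in each arc contains $D$. Let $t$ be small enough for Lemma~\ref{pack} to hold for all three arcs.

Let $E$ be a finite subset of $E(s,t)$. A finite family of closed arcs on a circle, with at most $M$ pairwise disjoint members, can be met by $M+1$ points. (Choose one point, discard the arcs through it, and treat the remaining intervals from left to right.) So there is a set $P\subset\partial\mathbb H^2$ of at most $9+12\pi/s$ points which meets $\gamma^{-1}I_k$ for all $\gamma\in E$ and $k=1,2,3$.

The ideal polygon spanned by $P$ has area at most $\pi|P|$. It contains the disjoint discs $\gamma^{-1}D$, $\gamma\in E$. Therefore $|E|\leq\pi(9+12\pi/s)/\mathrm{area}(D)$.
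\end{proof}

\subsection{The exotic invariant}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
Fix $j$ with the given sign of $\tau$. Two lifts $\hr$ of $\rho$ differ by a homomorphism from $\Gamma$ to the kernel of $\hG\to\cG$. Since $\mu$ is even on this kernel, the class
\[
w(\rho)=\psi\bmod2\ \in\ \Hom(\Gamma,\Z_2)=H^1(S,\Z_2)
\]
depends only on $\rho$.

Near a given maximal action, the lifts $A_i,B_i$ of the generators can be chosen continuously. They are regular by Theorem~\ref{index}, so their indices are locally constant. Hence $\psi$ and $w$ are locally constant.

It remains to evaluate $w$ on the actions $\rho_\epsilon$ of \eqref{models}. Let $e\in\widetilde{\Sp}(2n,\R)\subset\hG$ be the half-turn in the first coordinate of $\C^n$. It commutes with the image of $\widetilde{\SL}(2,\R)^n$, and $e^2$ generates $\pi_1\Sp(2n,\R)$. Let $\hr$ be the diagonal lift of $j^{\oplus n}$, with homomorphism $\psi$. Lift $\epsilon$ to a homomorphism $\tilde\epsilon:\Gamma\to\Z$. Then $\hr_\epsilon=e^{\tilde\epsilon}\hr$ is a lift of $\rho_\epsilon$. Denote its homomorphism by $\psi_\epsilon$.

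Let $\bar\nu$ be the homogenization of $\nu^+$. It is additive on commuting elements, and $\bar\nu(e)=\mu(e^2)/2=1$. The right-hand side of the formula in Theorem~\ref{index} is homogeneous, so $\nu=\bar\nu$ on the elements $\hr(\lambda)$ and $\hr_\epsilon(\lambda)$ with $\lambda$ non-central. Hence $\psi_\epsilon=\psi+\tilde\epsilon$, and $w(\rho_\epsilon)=w(j^{\oplus n})+\epsilon$. So $w$ is surjective on linear actions.
\end{proof}

\section{Conjecture}

For $n\geq3$, the linear actions with $\tau=n(g-1)$ form $3\times2^{2g}$ components \cite{GGM}, whereas $w$ takes only $2^{2g}$ values. We do not know whether the second Stiefel--Whitney class survives in $\cG$. Nor do we know whether a Hitchin representation can be joined to one of the $\rho_\epsilon$ through contact homeomorphisms.

Regularity also seems to matter. The construction of Section~\ref{sec:nonlinear} uses an infinite product for which we have only uniform convergence. On the circle, Ghys \cite{Ghy} proved that every smooth maximal action is smoothly conjugate to a Fuchsian one. Theorem~\ref{index} shows that, in every dimension, a maximal action has the same Maslov indices as a linear one. This is modest evidence for the following statement, which we have not proved.

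\begin{conjecture}
Every maximal action $\Gamma\to\cG^\infty$ is conjugate to a linear action by a smooth contactomorphism.
\end{conjecture}

\end{document}
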